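\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hol}{\mathcal O}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}
\title[Exact Resolutions]{Exact resolutions of graded row contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arveson's finite free resolution of a graded commuting row contraction is only weakly exact: its ranges are dense in its kernels, but seldom closed. We make it exact in two ways, keeping its length and Betti numbers. The polar parts of the maps between its free modules intertwine the shifts and their adjoints modulo every Schatten class $\mathcal S_p$, $p>2d$. The maps themselves become exact when the free modules are given polynomial weights.

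Both results rest on a proof that every homogeneous or quasi-homogeneous polynomial submodule has Shalit's stable division property. As an application we identify the $K$-homology class of every graded quotient of the $d$-shift, however singular its variety. This solves the graded case of Douglas's index problem.
\end{abstract}
\maketitle

\section{Introduction}

The main result of this paper strengthens Arveson's syzygy theorem for Hilbert modules \cite[Theorem 2.6]{Arv04} from weak exactness to exactness (Theorem \ref{main}). Weak exactness is enough to define Betti numbers. It does not carry information about operators from one term of a resolution to the next, because a map with dense range can even be compact.

The analytic tool is a division theorem with no loss of norm (Theorem \ref{division}). Division of this kind was proposed as a route to the Arveson--Douglas conjecture. That conjecture has recently been proved by other means, so that every graded quotient module now has a class in $K$-homology. Exact resolutions allow us to compute the class (Theorem \ref{index}).

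Section \ref{S:results} states the three theorems and compares them with earlier work. In Section \ref{S:gen} we construct generators that are adapted to all balls in $\C^d$ at once. Sections \ref{S:div}, \ref{S:res} and \ref{S:index} contain the proofs of the theorems, and Section \ref{S:ex} gives examples.

\section{Statement of results}\label{S:results}

Let $R=\C[z_1,\dots,z_d]$. Let $H^2$ be the Drury--Arveson space, in which the monomials are orthogonal and $\|z^\alpha\|^2=\alpha!/|\alpha|!$, and let $S_i$ be multiplication by $z_i$. A \emph{Hilbert module} is a Hilbert space $H$ on which $R$ acts through commuting operators $T_1,\dots,T_d$ with $\sum T_iT_i^*\le1$.

Fix positive integers $\gamma_1,\dots,\gamma_d$. We call $H$ \emph{graded} if it is an orthogonal sum of subspaces $H(n)$ with $T_iH(n)\subseteq H(n+\gamma_i)$. Vectors in $H(n)$ are \emph{homogeneous of grade} $n$; the word \emph{degree} is reserved for the total degree of a polynomial. We write $H^0$ for the algebraic sum of the $H(n)$, and $\|Y\|_{(n)}$ for the norm of the restriction of an operator $Y$ to $H(n)$. The module is \emph{finitely generated} if the $R$-module $H^0$ is. Its grades are then bounded below, and after a shift we assume that they are at least $2$. A \emph{free module} is $F=H^2\otimes G$, where $G$ is a finite-dimensional graded Hilbert space. A homogeneous orthonormal basis $e_1,\dots,e_r$ of $G$ identifies $F^0$ with $R^r$.

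By iterating free covers, Arveson \cite{Arv04} (for $\gamma_i=1$) and Eschmeier \cite[Section 3]{Esc} (in general) attached to every finitely generated graded Hilbert module its \emph{free resolution}
\begin{equation}\label{res}
0\longrightarrow F_m\overset{A_m}\longrightarrow\cdots\overset{A_2}\longrightarrow F_1\overset{A_1}\longrightarrow H\longrightarrow0,\qquad F_k=H^2\otimes G_k .
\end{equation}
The $F_k$ are free, the $A_k$ are bounded homomorphisms that preserve grades, and the range of each arrow is dense in the kernel of the next. With this numbering $m\le d+1$. The sequence is exact in each grade, since the homogeneous subspaces are finite-dimensional. For $k\ge2$, $A_k$ is multiplication by a polynomial matrix $A_k(z):G_k\to G_{k-1}$.

\begin{defn}
A \emph{subquotient} is a graded Hilbert module of the form $K/K'\cong K\ominus K'$, where $K'\subseteq K$ are closed graded submodules of a free module.
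\end{defn}

By dilation theory \cite{Arv98}, the pure graded Hilbert modules of finite rank are the graded quotients of free modules. They are subquotients, and so are their graded submodules. Our main result is the following.

\begin{thm}\label{main}
Let $H$ be a finitely generated graded Hilbert module with free resolution \eqref{res}.
\begin{enumerate}
\item[(i)] The partial isometries in the polar decompositions $A_k=V_k|A_k|$ form an exact sequence
$$
0\longrightarrow F_m\overset{V_m}\longrightarrow\cdots\overset{V_2}\longrightarrow F_1\overset{V_1}\longrightarrow H\longrightarrow0,
$$
and for $k\ge2$ and $1\le i\le d$,
\begin{equation}\label{est}
\|V_kS_i-S_iV_k\|_{(n)}+\|V_kS_i^*-S_i^*V_k\|_{(n)}\le C\,\frac{\log n}{\sqrt n}.
\end{equation}
In particular these commutators belong to $\mathcal S_p$ for all $p>2d$. If $H$ is a subquotient, the same holds for $V_1S_i-T_iV_1$ and $V_1S_i^*-T_i^*V_1$.
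\item[(ii)] There are nonzero homogeneous polynomials $p_1=1,p_2,\dots,p_m$ with the following property. Let $E_1=F_1$, and for $k\ge2$ let $E_k$ be the completion of $F_k^0$ in the norm
$$
\|x\|_k^2=\|p_{k-1}A_kx\|^2+\|p_kx\|^2 .
$$
Then
$$
0\longrightarrow E_m\overset{A_m}\longrightarrow\cdots\overset{A_2}\longrightarrow E_1\overset{A_1}\longrightarrow H
$$
is an exact sequence of Hilbert modules and bounded homomorphisms. If $H$ is pure and of finite rank, the last arrow is onto.
\end{enumerate}
\end{thm}

The substance of (i) is the estimate \eqref{est}. This sequence involves no choices, so it inherits the uniqueness of \eqref{res}. One cannot in general have exactness, unweighted free modules and true homomorphisms together (Proposition \ref{notclosed}). Both parts are deduced from the next result, and for (i) the uniformity of its constant is essential.

\begin{thm}\label{division}
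For every free module $F$ and every integer $c$ there is a constant $C$ with the following property. If $M\subseteq F^0$ is a graded submodule generated by elements of degree at most $c$, then there are nonzero homogeneous $g_1,\dots,g_s\in M$, with $s\le C$ and $\deg g_j\le C$, such that every $f\in M$ can be written
$$
f=\sum_ja_jg_j,\qquad a_j\in R,\qquad \sum_j\|a_jg_j\|^2\le C\|f\|^2 .
$$
Consequently $\overline M$ is the algebraic sum $\overline{Rg_1}+\cdots+\overline{Rg_s}$.
\end{thm}

Let $\Sp$ be the unit sphere of $\C^d$ and let $\pi$ be the quotient map onto the Calkin algebra. The Toeplitz extension is the $*$-homomorphism $\tau$ of $C(\Sp)$ with $\tau(z_i)=\pi(S_i)$ \cite{Arv98}. We apply it to matrices entrywise, and we orient $\Sp$ in $K$-homology by its class $[\tau]\in K_1(\Sp)$.

Let $H$ be an infinite-dimensional subquotient and let $X\subseteq\Sp$ be the set of common zeros of the polynomials that annihilate $H$. By Theorem \ref{main}(i),
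$$
\tau_H(f)=\pi(V_1)\tau(f)\pi(V_1)^*
$$
is a unital $*$-homomorphism sending $z_i$ to $\pi(T_i)$. It therefore factors through $C(X)$ and defines a class $[H]\in K_1(X)$.

If we localize the complex $0\to F_m^0\to\cdots\to F_1^0\to0$ at a point $\zeta\in\Sp\setminus X$, it becomes exact and hence splits. So the matrices $A_k(\zeta)$ form an exact complex. Put $G_+=G_1\oplus G_3\oplus\cdots$ and $G_-=G_2\oplus G_4\oplus\cdots$. Then
$$
D(\zeta)=\sum_{k\ge2}\bigl(A_k(\zeta)+A_k(\zeta)^*\bigr):G_+\longrightarrow G_-
$$
is invertible off $X$, and it defines a class $\sigma(H)\in K^0(\Sp,\Sp\setminus X)$.

\begin{thm}\label{index}
The class of $H$ is the Alexander dual of the class of its free resolution:
$$
[H]=\sigma(H)\cap[\tau]\quad\text{in }K_1(X).
$$
For every continuous square matrix function $g$ on $\Sp$ that is invertible on $X$,
\begin{equation}\label{indexformula}
\ind\tau_H(g)=\ind\tau\begin{pmatrix}g\otimes1&-1\otimes D^*\\ 1\otimes D&g^*\otimes1\end{pmatrix}.
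\end{equation}
\end{thm}

The right side of \eqref{indexformula} is an ordinary Toeplitz index on the sphere, given by the topological degree of the symbol \cite{Ven}.

\begin{rem}[Relation to the Arveson--Douglas theorem]
For the standard grading, Bruce and Dor-On \cite{BD} and Ding, Fang and Tang \cite{DFT1} proved that the projection $P$ onto a graded submodule satisfies $\|[P,S_i]\|_{(n)}=O(n^{-1/2})$. Schatten estimates for arbitrary polynomial submodules followed in \cite{DFT2}. Applied to \eqref{res}, these results control the projections $V_k^*V_k$ and $V_kV_k^*$. Theorem \ref{main}(i) controls the $V_k$ themselves. It shows that $F_k/\ker A_k$ and $\ker A_{k-1}$, besides being essentially normal, are unitarily equivalent modulo $\mathcal S_p$. We need the estimate for $P$ uniformly over families of submodules, and we prove it in that form (Proposition \ref{proj}).
\end{rem}

\begin{rem}[Stable division]
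For a single module, the conclusion of Theorem \ref{division} is the \emph{stable division property} of Shalit \cite{Sha}. He established it for monomial ideals and for homogeneous ideals in two variables, and showed that it implies essential normality. He also showed that a given generating set need not be stable. Biswas and Shalit \cite{BS} treated quasi-homogeneous ideals in two variables. As far as we know, the general case has remained open.

The closest result is the lifting theorem \cite[Theorem E]{DFT1}. It bounds the vector of coefficients in an auxiliary Hermitian metric that changes with $n$, and it does not bound the separate terms $a_jg_j$. Our proof has the same two analytic steps: local division by compactness, and $\bar\partial$-descent through syzygies with weights sampled at scale $n^{-1/2}$. The descent goes back to H\"ormander \cite[Section 7.6]{Hor}. The new step is Lemma \ref{exchange}, which produces one finite set of generators that serves on every ball.
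\end{rem}

\begin{rem}[Douglas's index problem]
Douglas \cite{Dou} posed the problem of identifying $[H]$, and proposed that it is a fundamental class of $X$. Guo and Wang \cite{GW} studied the class for $d=2,3$. Douglas, Tang and Yu \cite{DTY} identified it, in the Bergman space, for complete intersections that are smooth and transverse along the sphere. Douglas, Jabbari, Tang and Yu \cite{DJTY} computed it for monomial ideals by means of exact resolutions by essentially normal modules, and we follow them in using a resolution. Theorem \ref{index} allows arbitrary singularities, nilpotents and finite multiplicity. Its right side is the analogue, on the link $X$, of the class that Baum, Fulton and MacPherson \cite{BFM} attach to a coherent sheaf.
\end{rem}

\section{Generators}\label{S:gen}

The modules in this section need not be graded. We write $B(w,t)$ for an open ball in $\C^d$, $|f|_{w,t}$ for the supremum of $|f|$ on it, and $P_\ell$ for the space of elements of $R^r$ of degree at most $\ell$. Constants may change from line to line and may always depend on $d$.

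For $g\in P_\ell$, $\kappa\ge1$ and a scalar holomorphic function $a$, we have
\begin{gather}
|g|_{w,\kappa t}\asymp|g|_{w,t}\asymp\max_\alpha t^{|\alpha|}|\partial^\alpha g(w)|,\label{equiv}\\
|a(w)|\,|g|_{w,t}\le C\,|ag|_{w,t},\label{EM}
\end{gather}
with constants depending only on $r,\ell,\kappa$. It is enough to check this for $w=0$, $t=1$, where \eqref{equiv} is the equivalence of norms on $P_\ell$. Inequality \eqref{EM} is the Ehrenpreis--Malgrange lemma. To prove it, pass to a coordinate of $g$ and a complex line through $0$ on which the supremum is comparable to $|g|_{0,1}$. Some circle about $0$ in the unit disc stays at distance at least $1/(2\ell+2)$ from the zeros. Factoring shows that $|g|\ge C^{-1}|g|_{0,1}$ on that circle, and the maximum principle applies to $a$.

We say that a submodule $M\subseteq R^r$ has \emph{complexity at most $c$} if $r\le c$ and $M$ is generated by $M\cap P_c$. This property is invariant under the substitutions $z\mapsto w+tz$. Put $\hat R=\C[z_0,z_1,\dots,z_d]$. We use two classical finiteness facts.
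\begin{enumerate}
\item[(a)] The submodules of $\hat R^r$ generated by forms of degree $c$ have only finitely many Hilbert functions. This follows from generic freeness \cite[Theorem 14.4]{Eis} by Noetherian induction on the space of coefficients.
\item[(b)] The relations among $s$ elements of $P_\ell$ are generated by relations whose degree is bounded in terms of $d,r,s,\ell$ \cite{Her}.
\end{enumerate}

\begin{defn}
Nonzero elements $g_1,\dots,g_s$ of $M\subseteq R^r$ form a \emph{uniform generator with bound $b$} if $r,s,\deg g_j\le b$ and the following holds for all $w\in\C^d$ and $t>0$. Every $f\in\Hol(B(w,bt))\cdot M$ can be written on $B(w,t)$ as $\sum a_jg_j$, with $a_j$ holomorphic and
$$
\sum_j|a_j|_{w,t}\,|g_j|_{w,t}\le b\,|f|_{w,bt}.
$$
\end{defn}

\begin{prop}\label{uniform}
Every module of complexity at most $c$ has a uniform generator whose bound depends only on $c$. If the module is graded, the generator can be chosen homogeneous.
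\end{prop}

We first divide by polynomials that are allowed to depend on the ball. The following lemma and its proof are a variant of \cite[Theorem C]{DFT1}; the method goes back to Galligo \cite{Gal}.

\begin{lem}\label{local}
Given $c$, there are $\ell,\kappa,C$ such that, if $M$ has complexity at most $c$, $f\in M$, $w\in\C^d$ and $t>0$, then $f$ is a finite sum $\sum q_jh_j$ with $q_j\in R$, $h_j\in M\cap P_\ell$ and
$$
\sum_j|q_j|_{w,t}\,|h_j|_{w,t}\le C|f|_{w,\kappa t}.
$$
\end{lem}

\begin{proof}
We may take $w=0$ and $t=1$. Homogenize the elements of $M\cap P_c$ to degree $c$, and let $\hat M\subseteq\hat R^r$ be the module they generate. Setting $z_0=1$ maps the set of forms in $\hat M$ onto $M$. By (a), we may fix $r$ and the Hilbert function of $\hat M$. The set $\mathcal X$ of all submodules of $\hat R^r$ that are generated by forms and have this Hilbert function is closed in a product of Grassmannians, one for each degree. Hence it is compact.

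Fix $L\in\mathcal X$. Order the monomials $z^\alpha e_l$ first by $e_1>\dots>e_r$, and then lexicographically with $z_1>\dots>z_d>z_0$. Choose a Gr\"obner basis of $L$ consisting of monic forms $h_j$, with leading monomials $m_j$. Call a monomial \emph{standard} if no $m_j$ divides it. Define
$$
\Bigl\|\sum c_{\alpha l}z^\alpha e_l\Bigr\|_*=\sum|c_{\alpha l}|\rho^\alpha\eta_l ,
$$
and define $\|\cdot\|_*$ on $\hat R$ in the same way without the $\eta_l$. Choosing $1=\rho_0\ll\rho_d\ll\dots\ll\rho_1\ll\eta_r\ll\dots\ll\eta_1$ in turn, we arrange that $\|h_j-m_j\|_*<\frac12\|m_j\|_*$ for all $j$. Every $L'$ in some neighborhood of $L$ then contains forms $h_j'$ of the same degrees with $\|h_j'-m_j\|_*\le\frac12\|m_j\|_*$.

Let $f$ be a form. Sorting its monomials gives $f=\sum q_jm_j+v$, where $v$ is a combination of standard monomials and $\sum\|q_j\|_*\|m_j\|_*+\|v\|_*=\|f\|_*$. Replacing $m_j$ by $h_j'$ leaves an error of the same degree and of norm at most $\frac12\|f\|_*$. Iteration yields
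$$
f=\sum q_jh_j'+v,\qquad \sum\|q_j\|_*\|h_j'\|_*\le3\|f\|_*,
$$
with new forms $q_j$ and a new standard $v$. Thus the standard monomials span $\hat R^r/L'$ in each degree. Since $L$ and $L'$ have the same Hilbert function, they form a basis. So $v=0$ whenever $f\in L'$.

Take $L'=\hat M$ and set $z_0=1$, which does not change the norm of a form. On polynomials in $z_1,\dots,z_d$, Cauchy's estimates give $|\cdot|_{0,1}\le\|\cdot\|_*\le C|\cdot|_{0,\kappa}$ with $\kappa=2|\rho|$. This proves the lemma for $\hat M$ near $L$, and finitely many such neighborhoods cover $\mathcal X$.
\end{proof}

We now remove the dependence on the ball. Cramer's rule gives a well-conditioned basis of $M\cap P_\ell$ whose coefficients are polynomials in the center $w$. The idea is to expand those coefficients about the variable point $z$.

\begin{lem}\label{exchange}
Let $L$ be a linear subspace of $P_\ell$. There are nonzero $g_1,\dots,g_s\in R\cdot L$ such that, for all $w$, $t$ and $f\in L$,
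$$
f=\sum a_jg_j,\qquad a_j\in R,\qquad\sum|a_j|_{w,t}\,|g_j|_{w,t}\le C|f|_{w,t}.
$$
The numbers $s$, $\deg g_j$ and $C$ are bounded in terms of $r$ and $\ell$. If $L$ has a homogeneous basis, the $g_j$ can be chosen homogeneous.
\end{lem}

\begin{proof}
Let $f_1,\dots,f_k$ be a basis of $L\neq0$. For $\lambda=(\alpha,l)$ with $|\alpha|\le\ell$, put $|\lambda|=|\alpha|$ and let $\lambda f$ be the $l$th coordinate of $\partial^\alpha f/\alpha!$. For a list $I=(\lambda_1,\dots,\lambda_k)$ put $|I|=\sum|\lambda_i|$ and
$$
\Delta_I(w)=\det\bigl(\lambda_if_j(w)\bigr),\qquad\mu(w,t)=\max_I\,t^{|I|}|\Delta_I(w)|>0 .
$$
The numbers $t^{|I|}\Delta_I(w)$ are the coordinates of the exterior product of the polynomials $f_j(w+t\,\cdot)$. Translations by vectors of length at most $2$ act with uniformly bounded norm on $\bigwedge^kP_\ell$. Therefore
\begin{equation}\label{slow}
\mu(w',t)\le C\mu(w,t),\qquad|w'-w|\le2t .
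\end{equation}

For a list $J$ of length $k-1$, define
$$
\Psi_J(w,z)=\sum_{\lambda=(\alpha,l)}\Delta_{(\lambda,J)}(w)\,(z-w)^\alpha e_l .
$$
By Taylor's formula, this is the determinant whose first row is $(f_j(z))_j$ and whose other rows are $(\lambda f_j(w))_j$, $\lambda\in J$. So $\Psi_J(w,z)=\sum_jc_j(w)f_j(z)$ with polynomials $c_j$, and the coefficients of the expansion
$$
\Psi_J(z+v,z)=\sum_\beta v^\beta g_{J,\beta}(z)
$$
belong to $R\cdot L$. Our generators are the nonzero $g_{J,\beta}$. Their number and degrees are bounded. If the $f_j$ are homogeneous, then the determinant $\Psi_J$ is homogeneous in $(w,z)$ jointly, so each $g_{J,\beta}$ is homogeneous.

For $z\in B(w,t)$ and $|v|\le t$, the definition of $\Psi_J$ and \eqref{slow} give
$$
|\Psi_J(z+v,z)|\le Ct^{-|J|}\mu(z+v,t)\le Ct^{-|J|}\mu(w,t).
$$
Cauchy's estimates in $v$ now give
\begin{equation}\label{gbound}
t^{|\beta|}\,|g_{J,\beta}|_{w,t}\le Ct^{-|J|}\mu(w,t).
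\end{equation}
Given $w$ and $t$, choose $I$ with $t^{|I|}|\Delta_I(w)|=\mu(w,t)$, and let $J_i$ be $I$ with $\lambda_i$ deleted. The functionals $f\mapsto\lambda_if(w)$ form a basis of the dual of $L$, and the polynomials $\pm\Psi_{J_i}(w,\cdot)/\Delta_I(w)$ form the dual basis. Taking $v=w-z$, we obtain for $f\in L$
$$
f(z)=\sum_{i,\beta}\pm\frac{\lambda_if(w)}{\Delta_I(w)}\,(w-z)^\beta\,g_{J_i,\beta}(z).
$$
By \eqref{equiv} and \eqref{gbound}, each term contributes at most
$$
Ct^{-|\lambda_i|}|f|_{w,t}\cdot\frac{t^{|I|}}{\mu(w,t)}\cdot t^{-|J_i|}\mu(w,t)=C|f|_{w,t}
$$
to the sum that is to be estimated.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uniform}]
Take $\ell$ and $\kappa$ from Lemma \ref{local}, and apply Lemma \ref{exchange} to $L=M\cap P_\ell$. This space has a homogeneous basis when $M$ is graded. Together the lemmas write every $f\in M$ as $\sum a_jg_j$ with $\sum|a_j|_{w,t}|g_j|_{w,t}\le C|f|_{w,\kappa t}$. If $b>\kappa$, every element of $\Hol(B(w,bt))\cdot M$ is a uniform limit on $B(w,\kappa t)$ of elements of $M$. Montel's theorem, applied to the coefficients $a_j$, completes the proof.
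\end{proof}

\section{Existence of Stable Division}\label{S:div}

Call a smooth real function $\phi$ on $\C^d$ \emph{admissible} if, for some $\epsilon>0$, its Levi form is at least $\epsilon|\xi|^2$ and all its second derivatives are bounded by $1/\epsilon$. Constants in the next two results depend on $\phi$ only through $\epsilon$. Put $\|f\|_\phi^2=\int|f|^2e^{-\phi}$. On any ball of a fixed radius, Taylor's formula gives
\begin{equation}\label{affine}
\phi=2\operatorname{Re}h+O(1),\qquad h\text{ holomorphic and affine}.
\end{equation}

Cover $\C^d$ by the unit balls $U_x$ centered at the points of the lattice $(2d)^{-1/2}\mathbb Z^{2d}$. Let $\chi_x$ be a smooth subordinate partition of unity consisting of translates of one function. Order the lattice. A \emph{$q$-simplex} is a list $\mathbf x=(x_0<\dots<x_q)$ for which $U_{\mathbf x}=\bigcap U_{x_i}$ is nonempty. Each lattice point lies in boundedly many simplices, and there are no $q$-simplices for large $q$. For an alternating \v Cech cochain $a$ put
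$$
\|a\|^2=\sum_{\mathbf x}\int_{U_{\mathbf x}}|a_{\mathbf x}|^2e^{-\phi},
$$
and let $\delta$ denote the coboundary. For a nonzero $g\in P_\ell$ put $\omega_g(z)=|g|_{z,1}$.

\begin{lem}\label{vanish}
Let $q\ge1$. Every scalar holomorphic $q$-cocycle $a$ with $\|a\omega_g\|<\infty$ equals $\delta v$ for a holomorphic cochain $v$ with $\|v\omega_g\|\le C\|a\omega_g\|$. The constant depends only on $r,\ell,\epsilon$.
\end{lem}

\begin{proof}
Let $\tilde g=(\beta^{|\alpha|}\partial^\alpha g)_\alpha$, where $\beta^2=2d/\epsilon$. Then $|\tilde g|\asymp\omega_g$ and $|\partial_i\tilde g|\le|\tilde g|/\beta$. The Levi form of $\log|\tilde g|^2$ is therefore at most $\frac\epsilon2|\xi|^2$, so that of $\psi=\phi-\log|\tilde g|^2$ is at least $\frac\epsilon2|\xi|^2$. In the rest of this proof, norms are taken with the weight $e^{-\psi}$. By H\"ormander's estimate \cite[Lemma 4.4.1]{Hor}, a $\bar\partial$-closed $(0,k+1)$-form $y$ of finite norm on a convex open set equals $\bar\partial u$ with $\|u\|^2\le(4/\epsilon)\|y\|^2$.

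We prove the assertion for cochains of $\bar\partial$-closed $(0,k)$-forms, for all $k$, by induction on $q$. Put $v'_{\mathbf x}=\sum_x\chi_xa_{x\mathbf x}$. Then $\delta v'=a$, $\|v'\|+\|\bar\partial v'\|\le C\|a\|$, and $\bar\partial v'$ is a $(q-1)$-cocycle. If $q=1$, it is a global form. We solve $\bar\partial u=\bar\partial v'$ on $\C^d$ and take $v=v'-u$. If $q>1$, the induction hypothesis gives $\bar\partial v'=\delta y$ with $\bar\partial y=0$ and $\|y\|\le C\|a\|$. We solve $\bar\partial u_{\mathbf x}=y_{\mathbf x}$ on each $U_{\mathbf x}$ and take $v=v'-\delta u$.
\end{proof}

\begin{prop}\label{global}
Let $g_1,\dots,g_s$ be a uniform generator of $M$ with bound $b$, and let $\phi$ be admissible. Every $f\in M$ with $\|f\|_\phi<\infty$ equals $\sum a_jg_j$, with $a_j$ entire and $\sum\|a_jg_j\|_\phi^2\le C\|f\|_\phi^2$. The constant depends only on $b$ and $\epsilon$.
\end{prop}

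\begin{proof}
Consider the following assertion, whose case $q=0$ contains the proposition.

\smallskip
$(\mathrm A_q)$ \emph{For each $b$ there are $\rho\ge1$ and $C$ with this property. Let $(g_j)$ be a uniform generator, with bound $b$, of any module $M$. Let $f_{\mathbf x}\in\Hol(B(x_0,\rho))\cdot M$ be functions whose restrictions to the sets $U_{\mathbf x}$ form a $q$-cocycle, and suppose that}
$$
\|f\|_\rho^2:=\sum_{\mathbf x}\int_{B(x_0,\rho)}|f_{\mathbf x}|^2e^{-\phi}<\infty .
$$
\emph{Then $f=\sum a_jg_j$ on the $U_{\mathbf x}$, where the $a_j$ are scalar holomorphic cocycles with $\|a_j\omega_{g_j}\|\le C\|f\|_\rho$.}
\smallskip

For large $q$ this is vacuous, so we assume $(\mathrm A_{q+1})$ and prove $(\mathrm A_q)$. By fact (b), the module
$$
M'=\Bigl\{(u_1g_1,\dots,u_sg_s):u_j\in R,\ \sum u_jg_j=0\Bigr\}\subseteq R^{rs}
$$
has complexity bounded in terms of $b$. By Proposition \ref{uniform} it has a uniform generator $g_k'=(u_{kj}g_j)_j$, empty if $M'=0$, with a bound depending only on $b$. Let $\rho'$ be the corresponding radius in $(\mathrm A_{q+1})$. Put $t=\rho'+2$ and $\rho=bt+1$.

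Choose $h$ as in \eqref{affine} on $B(x_0,\rho)$, divide $f_{\mathbf x}e^{-h}$ by the uniform generator on $B(x_0,t)$, and multiply the result by $e^h$. By \eqref{equiv} and the mean value inequality, this gives $f_{\mathbf x}=\sum_j\tilde a_{j,\mathbf x}g_j$ on $B(x_0,t)$ with
$$
\int_{B(x_0,t)}|\tilde a_{j,\mathbf x}|^2\omega_{g_j}^2e^{-\phi}\le C\int_{B(x_0,\rho)}|f_{\mathbf x}|^2e^{-\phi}.
$$
Vertices of a simplex are less than $2$ apart, so $(\delta\tilde a_j)_{\mathbf x}$ is holomorphic on $B(x_0,\rho')$. The relation $\sum_j(\delta\tilde a_j)_{\mathbf x}g_j=0$ holds on $U_{\mathbf x}$, hence on that whole ball. Holomorphic relations among polynomials on a ball are generated by polynomial relations, by the flatness of the analytic local rings over $R$ and Cartan's Theorem B. Thus $(\mathrm A_{q+1})$ applies to $M'$ and the cocycle $f'=((\delta\tilde a_j)g_j)_j$, which satisfies $\|f'\|_{\rho'}\le C\|f\|_\rho$.

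Combining $(\mathrm A_{q+1})$ with Lemma \ref{vanish}, we find holomorphic $q$-cochains $v_k$ with
$$
f'=\sum_k(\delta v_k)g_k',\qquad\|v_k\omega_{g_k'}\|\le C\|f\|_\rho .
$$
Since $g_j\neq0$, it follows that $\delta\tilde a_j=\sum_ku_{kj}\delta v_k$. Hence the cochains $a_j=\tilde a_j-\sum_ku_{kj}v_k$ are cocycles, and $\sum a_jg_j=f$. Finally, \eqref{EM} gives $|u_{kj}|\omega_{g_j}\le C\omega_{g_k'}$, which yields the required bound.
\end{proof}

To return to $H^2$ we need a suitable weight. For the standard grading, $\phi=|z|^2$ will do.

\begin{lem}\label{transfer}
There are an admissible function $\phi$, depending only on $|z_1|,\dots,|z_d|$, and numbers $c_n>0$ such that
$$
\|f\|_{n\phi}^2\asymp c_n\|f\|^2
$$
whenever $n\ge1$ and $f\in R$ is homogeneous of grade $n'$ with $|n'-n|\le k$. The constants depend only on $\gamma$ and $k$.
\end{lem}

\begin{proof}
Write $z\ne0$ as $e^u\cdot\zeta=(e^{\gamma_iu}\zeta_i)_i$, with $u\in\mathbb R$ and $\zeta\in\Sp$. Then $u$ is a defining function for the sphere. For large $L$ and small $\eta$, the function $2u+Lu^2$ is therefore strictly plurisubharmonic near the shell $\bigl||z|^2-1\bigr|\le2\eta$ and negative on its inner boundary. The function $a(|z|^2-1-\eta)$, $a>0$, is negative on $\Sp$. It exceeds $2u+Lu^2$ on the inner boundary if $a$ is small, and on the outer boundary if $a$ is large. Choose one $a$ of each kind, and let $\phi$ be a regularized maximum \cite[Lemma I.5.18]{Dem} of the three functions, with $2u+Lu^2$ omitted off the shell. Then $\phi$ is strictly plurisubharmonic, equals $2u+Lu^2$ near $\Sp$, and equals $a(|z|^2-1-\eta)$ near infinity. In particular it is admissible.

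In these coordinates,
$$
\|f\|_{n\phi}^2=\int_\Sp|f(\zeta)|^2\Bigl(\sum\gamma_i|\zeta_i|^2\Bigr)\int_{\mathbb R}e^{2(n'-n+\sum\gamma_i)u}\,e^{-n(\phi(e^u\cdot\zeta)-2u)}\,du\,d\zeta .
$$
The function $\phi(e^u\cdot\zeta)-2u$ is convex in $u$, because $\phi$ is plurisubharmonic and invariant under rotation of the coordinates. It equals $Lu^2$ on a fixed interval $|u|\le u_0$, so it is at least $Lu_0|u|$ elsewhere. For large $n$ the inner integral is thus comparable to $n^{-1/2}$, uniformly in $\zeta$. Monomials are orthogonal on $\Sp$, with $\int_\Sp|\zeta^\alpha|^2\asymp(1+|\alpha|)^{1-d}\|z^\alpha\|^2$, and $1+|\alpha|\asymp n$ for the monomials of $f$. So we may take $c_n=n^{1/2-d}$. The remaining values of $n$ involve only finitely many finite-dimensional spaces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{division}]
Let $(g_j)$ be the homogeneous uniform generator of Proposition \ref{uniform}, let $\phi$ be as in Lemma \ref{transfer}, and let $f\in M$ have grade $n$. The functions $n\phi(z/\sqrt n)$ are admissible with a common $\epsilon$, and dilations preserve the bound of a uniform generator. So Proposition \ref{global} gives
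$$
f=\sum a_jg_j,\qquad\sum\|a_jg_j\|_{n\phi}^2\le C\|f\|_{n\phi}^2,
$$
with $C$ independent of $n$ and $M$. The circle action that defines the grading preserves $\|\cdot\|_{n\phi}$. We may therefore replace each $a_jg_j$ by its component of grade $n$, which replaces $a_j$ by a homogeneous polynomial. Lemma \ref{transfer}, applied to each coordinate, converts the inequality to the norm of $F$. For general $f\in M$ we add over the grades, which are orthogonal.

The summation map $\bigoplus\overline{Rg_j}\to\overline M$ thus has uniformly bounded preimages on a dense subspace, so it is onto.
\end{proof}

\section{Existence of Exact Resolutions}\label{S:res}

We begin with an inequality for a single generator. Let $a\in R$ and $g\in F^0$ be homogeneous, with $\deg g\le\ell$, and let the grade of $ag$ be within a fixed distance of $n$. Then
\begin{equation}\label{deriv}
\|a\,\partial^\alpha g\|\le Cn^{|\alpha|/2}\|ag\|,
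\end{equation}
with $C$ independent of $a$, $g$ and $n$. To see this, put $t=n^{-1/2}$ and write $n\phi=2\operatorname{Re}h+O(1)$ on $B(w,2t)$. Apply \eqref{equiv} and \eqref{EM} to $ae^{-h}$ and $g$, and use the mean value inequality. This gives
$$
t^{2|\alpha|}|a\,\partial^\alpha g|^2(w)\,e^{-n\phi(w)}\le Ct^{-2d}\int_{B(w,2t)}|ag|^2e^{-n\phi}.
$$
Integration in $w$ and Lemma \ref{transfer} give \eqref{deriv}.

The passage from division to commutators in the next proof is that of \cite{Sha} and \cite{BS}.

\begin{prop}\label{proj}
Let $M$ be as in Theorem \ref{division} and let $P$ be the projection onto $\overline M$. Then
$$
\|[P,S_i]\|_{(n)}+\|[P,S_i^*]\|_{(n)}\le Cn^{-1/2},
$$
where $C$ depends only on $F$ and $c$.
\end{prop}

\begin{proof}
We have $[P,S_i]^*=(1-P)S_i^*P$. By Theorem \ref{division}, it suffices to show that $S_i^*(ag)$ lies within $Cn^{-1/2}\|ag\|$ of $M$ when $g$ is one of the $g_j$ and $ag$ has grade $n$. We may assume that $n$ is large.

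Let $N=\sum z_k\partial_k$, so that $S_i^*=(N+1)^{-1}\partial_i$, and put $a'=S_i^*a$. The product rule gives
$$
(N+1)\bigl(S_i^*(ag)-a'g\bigr)=a\,\partial_ig-\sum_kz_ka'\,\partial_kg .
$$
In grade $n-\gamma_i$ we have $N+1\ge n/C$. Hence, by \eqref{deriv}, the number $e=\|S_i^*(ag)-a'g\|$ satisfies
$$
e\le Cn^{-1/2}(\|ag\|+\|a'g\|)\le Cn^{-1/2}(2\|ag\|+e).
$$
For large $n$ the last term can be absorbed on the left. Since $a'g\in M$, we are done.
\end{proof}

We now recover the polar part of a homomorphism $A$ by integrating the projections onto the graphs of its multiples $tA$. Proposition \ref{proj} applies to all these graphs with one constant.

\begin{prop}\label{polar}
Let $F'$ be free, let $H=K\ominus K'\subseteq F$ be a subquotient, and let $A:F'\to H$ be a bounded homomorphism that preserves grades. If $A=V|A|$ is its polar decomposition, then
$$
\|VS_i-T_iV\|_{(n)}+\|VS_i^*-T_i^*V\|_{(n)}\le Cn^{-1/2}\log n .
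$$
\end{prop}

\begin{proof}
Regard $A$ and $V$ as operators into $F$. The images under $A$ of the generators of $F'$ are polynomials in $K$. They are the columns of a polynomial matrix $B:F'\to K$ with $A=P_HB$.

We first bound the singular values of $A$ from below. Apply Theorem \ref{division} to $M=BF'^0+K'^0$, and write its generators as $g_j=Bx_j+y_j$ with $x_j\in F'^0$ and $y_j\in K'^0$ homogeneous. A vector $f$ of grade $n$ in the range of $A$ lies in $M$. Write it as $\sum a_jg_j$, with homogeneous $a_j$ as in the proof of that theorem. Then $x=\sum a_jx_j$ satisfies $Ax=f$. Choosing $\alpha$ in \eqref{deriv} so that $\partial^\alpha g_j$ is a nonzero constant, we get $\|a_j\|\le Cn^\nu\|a_jg_j\|$ for a fixed $\nu$. Hence $\|x\|\le Cn^\nu\|f\|$. So the nonzero singular values of $A$ in grade $n$ lie in
\begin{equation}\label{gap}
\bigl[\,C^{-1}n^{-\nu},\ \|A\|\,\bigr].
\end{equation}

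For $t>0$ consider the graded submodule
$$
M_t=\{(x,\,tBx+y):x\in F'^0,\ y\in K'^0\}\subseteq(F'\oplus F)^0 .
$$
The degrees of its generators are bounded independently of $t$. Its closure is the orthogonal sum of the graph of $tA$ and $0\oplus K'$. The corner from $F'$ to $F$ of the projection onto $\overline{M_t}$ is therefore
$$
Y_t=tA(1+t^2A^*A)^{-1}.
$$
Let $S$ denote $S_i$ or $S_i^*$. Proposition \ref{proj} gives $\|Y_tS-SY_t\|_{(n)}\le Cn^{-1/2}$ for all $t$. Put
$$
Z_n=\frac2\pi\int_{1/n}^{n^{\nu+1}}Y_t\,\frac{dt}t
=V\cdot\frac2\pi\Bigl(\arctan\bigl(n^{\nu+1}|A|\bigr)-\arctan\bigl(|A|/n\bigr)\Bigr).
$$
The integral shows that $\|Z_nS-SZ_n\|_{(n)}\le Cn^{-1/2}\log n$. The second expression and \eqref{gap} show that $V-Z_n$ has norm $O(1/n)$ in the grades $n$ and $n\pm\gamma_i$. Hence $\|VS-SV\|_{(n)}\le Cn^{-1/2}\log n$. Multiplying on the left by $P_H$ gives the result.
\end{proof}

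\begin{proof}[Proof of Theorem \ref{main}]
(i) The kernel of $V_k$ is that of $A_k$, and its range is the closure of the range of $A_k$. So the sequence is exact. The estimates follow from Proposition \ref{polar}. Each commutator shifts grades by a fixed amount, so its singular values are those of its restrictions to the homogeneous subspaces. These have dimension $O(n^{d-1})$, and $\sum n^{d-1-p/2}(\log n)^p$ converges for $p>2d$.

(ii) Suppose that $p_{k-1}$ has been chosen. Apply Theorem \ref{division} to $M=p_{k-1}A_kF_k^0$, and write its generators as $g_j=p_{k-1}A_kx_j$. Select one nonzero coordinate of each $g_j$, and let $p_k$ be the product of these coordinates.

The map $x\mapsto(p_{k-1}A_kx,p_kx)$ embeds $E_k$ isometrically as a submodule of $F_{k-1}\oplus F_k$. So $E_k$ is a Hilbert module, and its homogeneous subspaces are orthogonal. If $y\in F_{k-1}^0$ and $A_{k-1}y=0$, then the norm of $y$ in $E_{k-1}$ is $\|p_{k-1}y\|$. In particular $A_k:E_k\to E_{k-1}$ is a contraction.

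For such a $y$ we have $p_{k-1}y\in M$. Write $p_{k-1}y=\sum a_jg_j$ as in Theorem \ref{division} and put $x=\sum a_jx_j$, so that $A_kx=y$. The vector $p_ka_jx_j$ is a coordinate of $a_jg_j$ times a fixed vector polynomial. Hence $\|p_kx\|\le C\|p_{k-1}y\|$, and so $\|x\|_k\le C\|p_{k-1}y\|$. The kernel of $A_{k-1}$ in $E_{k-1}$ is graded, so these vectors $y$ are dense in it. It follows that $A_k$ maps $E_k$ onto that kernel. The map $A_m$ is injective on $E_m$ because it is injective in each grade.

Finally, if $H$ is pure of finite rank, there is a graded quotient map $Q$ of a free module onto $H$. Since $A_1$ is onto in each grade, we can lift the images of the generators and write $Q=A_1B$ with a polynomial matrix $B$. Hence $A_1$ is onto.
\end{proof}

\section{The Index Theorem}\label{S:index}

We first recall the cap product. The real algebraic set $X$ has an open neighborhood $U$ in $\Sp$ whose closure $Y$ retracts onto $X$. Choose $\epsilon>0$ below all singular values of $D$ on $\Sp\setminus U$, and put $a=D\max(|D|,\epsilon)^{-1}$. This is a contraction that is unitary off $U$. For any contraction $a$ define projections
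$$
e(a)=\begin{pmatrix}1-a^*a&(1-a^*a)^{1/2}a^*\\ a(1-a^*a)^{1/2}&aa^*\end{pmatrix},\qquad e_0=\begin{pmatrix}0&0\\0&1\end{pmatrix}.
$$
Then $\sigma(H)$ is represented by $\sigma_U=[e(a)]-[e_0]\in K_0(C_0(U))$. Pull back $[\tau]$ along the multiplication map $C_0(U)\otimes C(Y)\to C(\Sp)$, and take the product with $\sigma_U$. This gives a class $\sigma_U\cap[\tau]\in K_1(Y)$, whose image under the retraction is $\sigma(H)\cap[\tau]$.

\begin{proof}[Proof of Theorem \ref{index}]
Let $F_\pm=H^2\otimes G_\pm$ and split each $F_k$ as $\ker A_k\oplus(\ker A_k)^\perp$. Weak exactness shows that the polar part of $\sum_{k\ge2}(A_k+A_k^*):F_+\to F_-$ is
$$
W=\sum_{k\ge2}(V_k+V_k^*),\qquad\text{with}\quad WW^*=1,\quad1-W^*W=V_1^*V_1 .
$$
Put $w=\pi(W)$ and $q=\pi(V_1^*V_1)$. Then
$$
\tau(D)=w\,\tau(|D|)=\tau(|D^*|)\,w,\qquad\tau(|D|)\,q=0 .
$$
By Theorem \ref{main}(i), the entries of $w$ and $q$ commute with $\tau(C(\Sp))$.

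We use a relative commutant, as in Paschke duality \cite{Pas}. Let $\mathcal D$ consist of the elements of the Calkin algebra that commute with $\tau(C(\Sp))$ and are annihilated by $\tau(f)$ whenever $f|_Y=0$. It is a closed ideal in the commutant, and it contains $\tau(C_0(U))$ and the entries of $q$. Let $\mathcal B\subseteq\mathcal D$ be a separable $C^*$-subalgebra containing these elements. The formula $b\otimes f|_Y\mapsto b\,\tau(f)$ defines an extension of $\mathcal B\otimes C(Y)$ by the compact operators. Product with its class in $E$-theory \cite{CH} is a homomorphism
$$
\Phi:K_0(\mathcal B)\longrightarrow K_1(Y).
$$
By naturality, $\Phi(\tau_*\sigma_U)=\sigma_U\cap[\tau]$, while $\Phi[q]$ is the class of $f|_Y\mapsto q\,\tau(f)$. The latter is the image of $[H]$ in $K_1(Y)$, because $V_1$ implements a unitary equivalence of $q\,\tau$ with $\tau_H$. It therefore suffices to show that $\tau_*\sigma_U=[q]$ for a suitable $\mathcal B$.

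For $0\le s\le1$ put $\theta_s(t)=(1-s)\min(t/\epsilon,1)+s$ and $a_s=w\,\tau(\theta_s(|D|))$. This is a path of contractions from $\tau(a)$ to $w$, with entries in the commutant, and
$$
1-a_s^*a_s=\tau\bigl(1-\theta_s(|D|)^2\bigr)+s^2q,\qquad1-a_sa_s^*=\tau\bigl(1-\theta_s(|D^*|)^2\bigr).
$$
The two symbols on the right vanish off $U$. So the entries of $e(a_s)-e_0$ lie in $\mathcal D$. They depend continuously on $s$, and we may take $\mathcal B$ to contain them all. Since $e(w)=q\oplus1$, we conclude that
$$
\tau_*\sigma_U=[e(a_0)]-[e_0]=[e(w)]-[e_0]=[q].
$$

It remains to prove \eqref{indexformula}. Put $x_s=(1-s)\tau(D)+sw$ and, suppressing tensor factors,
$$
\Gamma_s=\begin{pmatrix}\tau(g)&-x_s^*\\ x_s&\tau(g)^*\end{pmatrix}.
$$
Since $x_s$ commutes with $\tau(g)$ and $\tau(g)^*$,
$$
\Gamma_s^*\Gamma_s=\bigl(\tau(g^*g)+x_s^*x_s\bigr)\oplus\bigl(\tau(gg^*)+x_sx_s^*\bigr),
$$
and $\Gamma_s\Gamma_s^*$ is the same with $g$ and $g^*$ interchanged. For some $c>0$ we have $x_s^*x_s\ge c\,\tau(D^*D)$ and $x_sx_s^*\ge c\,\tau(DD^*)$. At each point of $\Sp$ either $g$ or $D$ is invertible. So every $\Gamma_s$ is invertible, and $\ind\Gamma_0=\ind\Gamma_1$.

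Now $\Gamma_1$ is the direct sum of $q\,\tau(g)$ and a block in which $w$ is unitary. Scaling $g$ to $0$ deforms that block, through invertible elements, to the image of a unitary operator. Hence $\ind\Gamma_1=\ind\tau_H(g)$.
\end{proof}

\section{Examples}\label{S:ex}

We first show that the resolution \eqref{res} has to be modified if it is to be exact. The set $X$ is defined as in Section \ref{S:results} for any finitely generated graded $H$.

\begin{prop}\label{notclosed}
If $X$ is neither empty nor the whole sphere, then the range of $A_2$ is not closed.
\end{prop}

\begin{proof}
The cokernel of $A_2(\zeta)$ is the fiber of $H^0$ at $\zeta$. By Nakayama's lemma, the least eigenvalue of $A_2(\zeta)A_2(\zeta)^*$ vanishes exactly on $X$. It is continuous on the connected space $\Sp$, so its values fill an interval $[0,\epsilon]$ with $\epsilon>0$. Since $\tau$ is injective, this interval lies in the spectrum of $A_2A_2^*$.
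\end{proof}

\begin{rem}[The rate of decay]
Let $d\ge2$ and $H=H^2/\overline{z_1R}$, with the standard grading. Then $A_2=S_1$, and $V_2$ is the unweighted shift in $\alpha_1$ on the normalized monomials. On $z_2^n$, the commutator $V_2S_1-S_1V_2$ has norm
$$
\sqrt{2/(n+2)}-\sqrt{1/(n+1)}\asymp n^{-1/2}.
$$
So the power of $n$ in \eqref{est} is optimal. We do not know whether the logarithm can be removed. Some hypothesis on $H$ is needed for $V_1$: if $H=H^2$ and $T_i=S_i/2$, then $V_1=1$ and $V_1S_i-T_iV_1$ is not compact.
\end{rem}

\begin{rem}[Singular complete intersections]
Let $H$ be the quotient of $H^2$ by a regular sequence $p=(p_1,\dots,p_k)$ of homogeneous polynomials, with $k<d$. The algebraic part of \eqref{res} is isomorphic to the Koszul complex of $p$. So $\sigma(H)$ is the pullback of the Bott class under $p:\Sp\to\C^k$. If $v$ is a small regular value of this map, replacing $p$ by $p-v$ does not change $\sigma_U$. By Theorem \ref{index} and the Thom isomorphism, $[H]$ is the image, under the retraction onto $X$, of the fundamental class of the framed manifold $\Sp\cap p^{-1}(v)$.

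This applies, for instance, to the Whitney umbrella $z_1^2z_2=z_3^2$ with $\gamma=(1,2,2)$, whose link is singular along a circle.
\end{rem}

\begin{rem}[The role of the grading]
Without a grading, the completion of an algebraic free resolution need not even be weakly exact. Let $d=5$ and $u=16z_1z_2z_3z_4$. We use the observation of Richter and Sundberg that $1-u$ is not cyclic in $H^2$; see \cite{APRS}. Stirling's formula gives $\|u^n\|^2\asymp n^{3/2}$ and $\|z_5^3u^n\|^2\asymp n^{-3/2}$. Hence
$$
h=\sum_{n\ge0}z_5^3u^n\qquad\text{and}\qquad\xi=\sum_{n\ge0}\frac{u^n}{\|u^n\|^2}
$$
belong to $H^2$. The vector $(-h,1)$ lies in the kernel of the row $(1-u,\ z_5^3)$. The polynomial vectors in that kernel are $(-z_5^3f,\,(1-u)f)$, $f\in R$. All of them are orthogonal to $(0,\xi)$, but $(-h,1)$ is not.
\end{rem}

\end{document}
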